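\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Isolated invariant sets without periodic orbits]{Isolated Invariant Sets of 3D Reeb Flows\\ without Periodic Orbits Are of Denjoy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local 3D Weinstein conjecture of Hryniewicz and Le Calvez asks for a periodic orbit in every non-empty compact isolated invariant set of a three-dimensional Reeb flow. They proved it for smooth tori. We treat arbitrary isolated invariant sets and show that the conjecture can fail in only one way. The set must have a cross-section and, once the components of its trace on the section are collapsed, all recurrent dynamics must be given by Denjoy blow-ups of minimal interval exchanges. The same holds for area-preserving surface homeomorphisms, and for these every such blow-up occurs.
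\end{abstract}

\subjclass[2020]{37J12; 37B30; 37E30; 53E50}

\maketitle

\section{Introduction}

This paper describes the isolated invariant sets of three-dimensional Reeb flows that contain no periodic orbit. We first fix some vocabulary. A compact invariant set of a flow, or of a homeomorphism, is \emph{isolated} if it is the largest invariant subset of one of its neighborhoods. A point is \emph{recurrent} if it lies in its own $\omega$-limit set. A \emph{cross-section} for a compact invariant set $\Lambda$ of a flow on a $3$-manifold is a surface that is properly embedded in an open neighborhood of $\Lambda$, is transverse to the flow, and meets every orbit in~$\Lambda$. Our starting point is the following problem.

\begin{Conjecture}[Hryniewicz and Le Calvez \cite{HLC}]\label{conj}
Let $\Lambda\neq\varnothing$ be compact, invariant and isolated for a smooth Reeb flow in dimension three. Then some orbit in $\Lambda$ is periodic.
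\end{Conjecture}

When $\Lambda$ is a closed $3$-manifold this is the theorem of Taubes \cite{Taubes}. The main result of \cite{HLC}, deduced from the index theorem of Le Calvez and Yoccoz \cite{LCY}, is the case of a smoothly embedded torus. There are two related results for flows that enter and leave a compact region. Eliashberg and Hofer \cite{EH} proved that, for a contact form on $\R^3$ that is standard at infinity, a trapped orbit forces a periodic one. Colin, Ghiggini and Honda \cite{CGH} proved that a taut balanced sutured contact manifold without periodic orbits is a product.

Our main theorem makes no assumption on $\Lambda$. To state it we need a class of model systems. A \emph{Denjoy exchange} is a minimal, locally increasing homeomorphism $T$ of a Cantor set $Z\subset\R$, or any system conjugate to one. Under such a map the preimage of a small interval of $Z$ is an interval. So $Z$ has a finite partition into open and closed intervals, each mapped increasingly onto an interval. If $\mu$ is an invariant probability measure, then
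\begin{equation}\label{def_h}
h\colon Z\to[0,1],\qquad h(x)=\mu\bigl(Z\cap(-\infty,x]\bigr)
\end{equation}
is continuous and onto, it identifies only the two endpoints of each gap, and $h\circ T-h$ is locally constant. Thus $T$ is a minimal interval exchange transformation with countably many orbits doubled. The simplest examples are Denjoy's minimal sets in the circle.

Let $Q$ be a compact invariant set of a surface homeomorphism $f$. Write $\widehat Q$ for the space of connected components of $Q$, and $\widehat f$ for the induced homeomorphism. We say that $Q$ is \emph{of Denjoy type} if the following hold.
\begin{itemize}
\item[(D1)] Every component of $Q$ is cellular, that is, a decreasing intersection of closed discs. No component is periodic.
\item[(D2)] Every recurrent point of $\widehat f$ lies in a minimal set on which $\widehat f$ is a Denjoy exchange.
\end{itemize}
A compact invariant set $\Lambda$ of a flow is \emph{of Denjoy type} if it has a cross-section $\Sigma$ such that $\Lambda\cap\Sigma$ is of Denjoy type for the return map.

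\begin{Theorem}\label{thm_reeb}
Let $\Lambda$ be a compact isolated invariant set of a smooth Reeb flow on a $3$-manifold. Then either $\Lambda$ contains a periodic orbit, or $\Lambda$ is of Denjoy type.
\end{Theorem}

The second alternative is very restrictive, and can often be excluded by looking at a small part of $\Lambda$.

\begin{Corollary}\label{cor_reeb}
Conjecture~\ref{conj} holds in each of the following cases.
\begin{itemize}
\item[(a)] $\Lambda$ has an interior point.
\item[(b)] $\Lambda$ contains a non-empty compact invariant set that is locally connected.
\item[(c)] The \v Cech cohomology group $\check H^2(\Lambda;\Z)$ is not zero.
\item[(d)] $\Lambda$ contains a minimal set $K$ with $\dim\check H^1(K;\Q)\le1$, for instance a solenoid.
\end{itemize}
\end{Corollary}

The theorem of \cite{HLC} says that a smooth invariant torus without periodic orbits is not isolated. By (b), such a torus, even a wildly embedded one, is not contained in \emph{any} isolated invariant set without periodic orbits.

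The contact condition is used only to produce a cross-section with an exact area form. This reduces Theorem~\ref{thm_reeb} to the next statement, which needs no differentiability. Here an \emph{area} is a Borel measure that is finite on compact sets and positive on non-empty open sets.

\begin{Theorem}\label{thm_maps}
Let $f\colon O\to O'$ be an area- and orientation-preserving homeomorphism between open subsets of an oriented surface $\Sigma$. Let $Q\subset O$ be a compact isolated invariant set that contains no component of $\Sigma$. Then either $Q$ contains a periodic orbit, or $Q$ is of Denjoy type.
\end{Theorem}

This addresses the second conjecture of \cite{HLC}, on Hamiltonian diffeomorphisms of surfaces, since those have fixed points on every closed component. It also yields a closing lemma in which isolation takes the place of hyperbolicity.

\begin{Corollary}\label{cor_maps}
Let $f$ and $Q$ be as in Theorem~\ref{thm_maps}, and let $Z\subset\widehat Q$ be a minimal set that is not a Denjoy exchange. Then every neighborhood of the union of the components in $Z$ contains a periodic orbit. In particular, if $Q$ is totally disconnected, every minimal set in $Q$ is a Denjoy exchange or a Hausdorff limit of periodic orbits.
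\end{Corollary}

The closest precedent we know for these conclusions is the work of Handel \cite{Handel}, who related isolated one-dimensional minimal sets in $3$-manifolds to minimal sets of flows on surfaces. Earlier, Thomas \cite{Thomas} had shown that solenoids are never isolated. Here the dimension is arbitrary, and the minimal sets need not be isolated themselves.

The proof of Theorem~\ref{thm_maps} has three steps. First, an isolating block for the suspension retracts onto its exit surface, so every trapped orbit follows a geodesic of that surface. Second, two geodesics coming from the closure of a recurrent orbit cannot cross. Third, the resulting laminations, for smaller and smaller blocks, order the components of $Q$. That crossings force periodic orbits is a familiar principle for homeomorphisms isotopic to the identity; see Le Calvez and Tal \cite{LCT} and Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL}. We need the periodic orbit to lie in the given set, and we obtain this from a direct winding number argument.

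We end the introduction with a converse, which shows that no Denjoy exchange can be removed from Theorem~\ref{thm_maps}. Its proof is modeled on the plugs of Schweitzer \cite{Schweitzer} and G.~Kuperberg \cite{Kuperberg}.

\begin{Theorem}\label{thm_real}
Every Denjoy exchange is conjugate to the restriction of an area- and orientation-preserving homeomorphism of $S^2$ to a compact isolated invariant set.
\end{Theorem}

\begin{Remark}
These examples are only continuous. This paper does not decide whether the second alternative of Theorem~\ref{thm_reeb} occurs for a non-empty set and a $C^\infty$ Reeb flow, so it neither proves nor disproves Conjecture~\ref{conj} in full. It determines what any counterexample must look like.
\end{Remark}

\section{Proof of Theorem~\ref{thm_reeb}}

In this section we take Theorem~\ref{thm_maps} for granted. Let $\lambda$ be the contact form and $X$ its Reeb vector field. The first lemma does not use isolation.

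\begin{Lemma}\label{lemma_section}
A compact invariant set $\Lambda$ of $X$ without periodic orbits has a cross-section.
\end{Lemma}

\begin{proof}
We first reduce to a closed manifold. Let $U$ be a compact neighborhood of $\Lambda$ with smooth boundary, and let $Y$ be its double. As $Y$ is parallelizable, the cooriented plane field $\ker\lambda$ is given by a map $U\to S^2$. It extends to $Y$ by composing with the folding map $Y\to U$. A cooriented plane field that is a positive contact structure near a closed set is homotopic, relative to a neighborhood of that set, to a contact structure; see \cite{Eliashberg} and \cite[Theorem~1.1]{BEM}. So we may assume that $\lambda$ is a contact form on~$Y$.

Next we make the form nondegenerate without changing the flow on $\Lambda$. Let $\mathcal F$ be the Fr\'echet space of smooth functions on $Y$ that vanish to infinite order along $\Lambda$. For $u\in\mathcal F$, the Reeb vector field of ${\rm e}^u\lambda$ equals $X$ on $\Lambda$. Let $\mathcal F_n\subset\mathcal F$ be the open set of those $u$ for which all periodic orbits of period at most $n$, iterates included, are nondegenerate. We check that $\mathcal F_n$ is dense. Given $u\in\mathcal F$, the union $\Pi$ of the periodic orbits of ${\rm e}^u\lambda$ of period at most $n$ is compact and disjoint from $\Lambda$. Choose a smooth function $\chi$ equal to $1$ near $\Pi$ and to $0$ near $\Lambda$. Since nondegenerate forms are dense, there are $v_k\to0$ in $C^\infty(Y)$ with ${\rm e}^{u+v_k}\lambda$ nondegenerate. For large $k$, all periodic orbits of ${\rm e}^{u+\chi v_k}\lambda$ of period at most $n$ lie in the interior of $\{\chi=1\}$. Hence $u+\chi v_k\in\mathcal F_n$. By Baire's theorem, ${\rm e}^u\lambda$ is nondegenerate for some $u\in\mathcal F$.

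By a theorem of Colin, Dehornoy and Rechtman \cite[Theorem~1.1]{CDR}, a nondegenerate Reeb vector field on a closed $3$-manifold is carried by a broken book decomposition. In particular, there are a link $B$ of periodic orbits of ${\rm e}^u\lambda$ and a foliation of $Y\setminus B$ whose leaves are properly embedded in $Y\setminus B$ and transverse to the Reeb vector field. The link $B$ misses $\Lambda$. The points of $\Lambda$ whose orbit meets a given leaf form an open subset of $\Lambda$, so finitely many leaves meet all orbits in $\Lambda$. Their union, intersected with a small neighborhood of $\Lambda$, is a cross-section for the flow of~$X$.
\end{proof}

Now let $\Lambda$ be isolated and without periodic orbits. Let $\Sigma$ be a cross-section and put $Q=\Lambda\cap\Sigma$. The first return map $f$ is a diffeomorphism between neighborhoods of the compact set $Q$, and it preserves the area form ${\rm d}\lambda|_\Sigma$. An orbit of $f$ that stays close to $Q$ lies on a trajectory that stays close to $\Lambda$, so $Q$ is isolated. By Stokes' theorem, $\Sigma$ has no compact component. Theorem~\ref{thm_maps} shows that $Q$ is of Denjoy type, and Theorem~\ref{thm_reeb} follows.

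\begin{proof}[Proof of Corollary~\ref{cor_reeb}]
Suppose that $\Lambda$ is of Denjoy type, with $\Sigma$, $Q$, $f$ as above. We exclude each case.

In case (a), some component of $Q$ has positive area, and is therefore periodic. In case (b), the trace of the locally connected set on $\Sigma$ is compact and locally connected. It has finitely many components, so again some component of $Q$ is periodic. Both conclusions contradict (D1).

By (D1) and the Vietoris--Begle theorem, $\check H^k(Q)=\check H^k(\widehat Q)=0$ for $k\geq1$. Since $\Lambda$ is the mapping torus of $f|_Q$, the Wang sequence gives $\check H^2(\Lambda)=0$. This excludes (c).

In case (d), the image $Z$ of $K\cap Q$ in $\widehat Q$ carries a Denjoy exchange $T$. Consider $f^*-{\rm id}$ acting on locally constant functions $K\cap Q\to\Q$. By the Wang sequence its cokernel embeds in $\check H^1(K;\Q)$. Integration against an invariant probability measure is well defined on this cokernel and sends the constant $1$ to $1$. Hence all open and closed sets have rational measure. Push the measure forward to $Z$ and define $h$ by \eqref{def_h}. Then $h\circ T-h$ takes finitely many values, all rational. So $h$ takes finitely many values on a dense orbit, which is impossible.
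\end{proof}

\section{Proof of Theorem~\ref{thm_maps}}

Assume that $Q$ is non-empty and has no periodic point. We work with the suspension of $f$. In $O\times[0,1]$, glue $(x,1)$ to $(f(x),0)$ whenever $f(x)\in O$, and delete the points of $O\times\{0,1\}$ that were not glued. The result is an oriented topological $3$-manifold $M$. It has a local flow $\phi^s$, an invariant measure that is finite on compact sets and positive on open sets, and a map $t\colon M\to\R/\Z$ with $t\circ\phi^s=t+s$. We identify $t^{-1}(0)$ with $O\cap O'$. The suspension $\Lambda$ of $Q$ has three properties:
\begin{itemize}
\item[(P1)] it is a compact isolated invariant set;
\item[(P2)] it contains no component of $M$;
\item[(P3)] none of its orbits is periodic.
\end{itemize}

A \emph{block} is a compact $3$-manifold $N\subset M$ whose boundary consists of two disjoint compact surfaces $R_-$ and $R_+$, and of orbit segments from $\partial R_-$ to $\partial R_+$. The surfaces lie in local sections, and the flow enters through $R_-$ and leaves through $R_+$. Let $A\subset\Int R_+$ be the compact set of points whose backward orbit stays in $N$. Every other point of $R_+$ is the end of a \emph{crossing segment}, an orbit segment in $N$ starting on $R_-$. If a compact surface $R'\subset R_+$ is a neighborhood of $A$, then deleting the crossing segments that end outside $R'$ gives a block with exit set $R'$ and the same maximal invariant set. We call this \emph{trimming}.

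By (P1) there is a block $N$ with maximal invariant set $\Lambda$. It is obtained by trimming an isolating block in the usual sense; see \cite{CE} for smooth flows and \cite{Churchill,SG} for continuous ones. By (P2), every component of $N$ meets $R_-\cup R_+$. It then contains a crossing segment, since otherwise the flow-out of $R_-$ or $R_+$ inside $N$ would have infinite measure. After one trimming we may therefore assume that $\partial R_+$ meets every component of $N$. This persists under further trimming.

The components of $N$ can be treated separately, so we assume that $N$ is connected. Lemmas \ref{lemma_retract}--\ref{lemma_simple} hold for any connected block with $\partial R_+\ne\varnothing$ whose maximal invariant set is non-empty and satisfies (P3). Later we apply them to smaller blocks too.

Extend the flow and the map $t$ to
\[
W=\bigl(R_-\times(-\infty,0]\bigr)\cup N\cup\bigl(R_+\times[0,+\infty)\bigr),
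\]
letting the flow act by translation on the two ends. This flow is complete and has no periodic orbit. Let $\widetilde W$ be the universal cover, with deck group $G=\pi_1(N)$. Preimages in $\widetilde W$ carry a tilde. Lift $t$ to $\tau\colon\widetilde W\to\R$. Then $\tau\circ\gamma=\tau+\theta(\gamma)$ for a homomorphism $\theta\colon G\to\Z$.

Let $P$ be the space of orbits in $\widetilde W$, and write $[p]\in P$ for the orbit of $p$. We parametrize each $a\in P$ so that $\tau(a(s))=s$. Then $(a,s)\mapsto a(s)$ identifies $P\times\R$ with $\widetilde W$, and
\begin{equation}\label{action}
\gamma(a(s))=(\gamma a)(s+\theta(\gamma)).
\end{equation}
So $P\cong\tau^{-1}(0)$ is a simply connected surface with non-empty boundary. In particular, $N$ is aspherical. The group $G$ acts on $P$ preserving the orientation. It acts \emph{freely}, because an orbit fixed by $\gamma\neq1$ would project to a periodic orbit.

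\begin{Lemma}\label{lemma_retract}
The inclusions $R_\pm\hookrightarrow N$ are homotopy equivalences.
\end{Lemma}

This is a topological counterpart of the product theorem of \cite{CGH}. Finite covers are used to recognize products in \cite{FV}, and the doubling argument below comes from \cite{LN}.

\begin{proof}
By time reversal it suffices to treat $R_+$. Let $b_k=\dim H^k(N,R_+;\Q)$ be the Betti numbers of the Conley index. As $\varnothing\ne R_+\neq\partial N$, we have $b_0=b_3=0$. The time-one map induced on $N/R_+$ is homotopic to the identity, is constant near the base point, and has no other fixed point. The Lefschetz formula gives $\chi(N/R_+)=1$, that is, $b_1=b_2$.

We use the following theorem of McCord, Mischaikow and Mrozek \cite{MMM}. Consider an isolating neighborhood for a flow on a compact ANR. Suppose that some local section meets it in a closed set and is hit by the forward orbit of each of its points. If $b_{2k}=b_{2k-1}$ for all $k\geq0$, and the $b_k$ are not all zero, then the neighborhood contains a periodic orbit. Apply this in $W$, compactified by two rest points, with the section $t^{-1}(0)$. We get $H_*(N,R_+;\Q)=0$. In particular $R_+$ is connected. The same argument shows that the preimage of $R_+$ in any connected finite cover of $N$ is connected.

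The group $H=\pi_1(R_+)$ is free. The map $H_1(H;\Q)\to H_1(G;\Q)$ is an isomorphism, and $H_2(G;\Q)=H_2(N;\Q)=0$. By Stallings \cite{Stallings}, in a group with $H_2(G;\Q)=0$, elements that are independent in $H_1(G;\Q)$ freely generate a free subgroup. So $H\to G$ is injective.

Suppose that $g\in G\setminus H$. The double of $N$ along $R_+$ has fundamental group $G*_HG$. The two inclusions $i_1$, $i_2$ of $G$ in this group agree on $H$ and differ at $g$. Fundamental groups of compact $3$-manifolds are residually finite, by \cite{Hempel} and geometrization. So there is a homomorphism $\rho$ to a finite group with $\rho i_1(g)\neq\rho i_2(g)$. Then $\{\gamma\mid\rho i_1(\gamma)=\rho i_2(\gamma)\}$ is a proper subgroup of finite index in $G$ that contains $H$. In the corresponding cover, $R_+$ has a homeomorphic lift, so its preimage is disconnected. This contradiction shows that $H=G$. Both spaces are aspherical, and the lemma follows.
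\end{proof}

Write $R=R_+$. The group $G=\pi_1(R)$ is free. Fix a strong deformation retraction of $N$ onto $R$, and lift it to $r_u\colon\widetilde N\to\widetilde N$, $u\in[0,1]$, with $r_0={\rm id}$ and $r_1(\widetilde N)=\widetilde R$. For a compact invariant set $K\subset\Lambda$, let $P_K$ be the set of orbits in $\widetilde K$. It is closed in $P$ and lies in the plane $\Int P$. For $a\in P_\Lambda$, put $c_a(s)=r_1(a(s))$.

By Brouwer's translation theorem \cite{Brouwer}, all orbits of an orientation-preserving plane homeomorphism without fixed points tend to infinity. Hence:
\begin{itemize}
\item[(B)] if $a\in P_\Lambda$ and $\gamma\neq1$, then $\gamma^na$ leaves every compact subset of $P$ as $|n|\to\infty$.
\end{itemize}
Since $\tau$ is unbounded along $a$, infinitely many $\gamma\in G$ move $a$ to an orbit that meets a fixed compact fundamental domain in $\widetilde N$. By (B), $G$ is neither trivial nor cyclic. So we can fix a hyperbolic metric with geodesic boundary on $R$. Then $\widetilde R$ is a convex subset of the hyperbolic plane whose limit set is a Cantor set. Denote its distance by $d$.

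By compactness of $N$ and equivariance, there is $\kappa>0$ such that
\begin{equation}\label{estimates}
\begin{aligned}
|\tau(r_up)-\tau(p)|&\le\kappa, &\qquad |\tau(x)-\tau(y)|&\le\kappa\, d(x,y)+\kappa,\\
d(r_1r_up,r_1p)&\le\kappa, & d(r_1\phi^sp,r_1p)&\le\kappa|s|+\kappa,
\end{aligned}
\end{equation}
whenever $x,y\in\widetilde R$ and $p,\phi^sp\in\widetilde N$.

\begin{Lemma}\label{lemma_track}
For $a\in P_\Lambda$, the curve $c_a$ stays at uniformly bounded Hausdorff distance from an oriented complete geodesic $g_a\subset\widetilde R$, along which $\tau$ runs from $-\infty$ to $+\infty$. The map $a\mapsto g_a$ is continuous, equivariant and proper. No $g_a$ projects to a closed geodesic; in particular $g_a\subset\Int\widetilde R$.
\end{Lemma}

\begin{proof}
By \eqref{estimates},
\[
\kappa^{-1}|s-s'|-3\le d(c_a(s),c_a(s'))\le\kappa|s-s'|+\kappa .
\]
So the $c_a$ are uniform quasi-geodesics, depending continuously on $a$. The Morse lemma gives $g_a$ and its continuity. Equivariance follows from \eqref{action}. If $g_a$ meets a given compact set, then some $c_a(s)$ lies in a slightly larger one. This bounds $|s|$, hence $c_a(0)$, hence $a(0)$. So the map is proper. If $g_a$ were the axis of some $\gamma\neq1$, properness would confine all $\gamma^na$ to a compact set, contrary to~(B).
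\end{proof}

\begin{Lemma}\label{lemma_comp}
The geodesic $g_a$ depends only on the component of $a$ in $P_\Lambda$. Every component of $\widetilde Q=P_\Lambda\times\Z$ has arbitrarily small compact open neighborhoods that project homeomorphically onto open and closed subsets of $Q$. Moreover, {\rm (D1)} holds.
\end{Lemma}

\begin{proof}
Oriented complete geodesics in $\widetilde R$ are pairs of distinct points of a Cantor set. They form a locally compact totally disconnected space, which gives the first claim. By properness, $\widetilde Q$ is a union of compact open sets. So each of its components is compact and has a basis of compact open neighborhoods. The group $G$ is torsion-free and acts properly discontinuously on $\widetilde Q$. Hence a component is disjoint from all its translates, and so is a small neighborhood of it. This gives the second claim. In particular, the components of $Q$ are the homeomorphic images of the sets $C\times\{k\}$, with $C$ a component of $P_\Lambda$ and $k\in\Z$.

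If such an image had period $n$, some $\gamma\neq1$ would send $C\times\{k\}$ to $C\times\{k+n\}$. Then $\gamma C=C$, contrary to (B).

It remains to see that $C$ does not separate the plane $\Int P$, since non-separating plane continua are cellular. The set $P\setminus P_\Lambda$ is the union of $[\widetilde R_-]$ and $[\widetilde R_+]$. Both are connected by Lemma~\ref{lemma_retract}, and both contain $\partial P$. So $P\setminus P_\Lambda$ misses every bounded complementary domain $D$ of $C$ in $\Int P$. If there were such a $D$, then $C\cup D$ would be a connected subset of $P_\Lambda$ larger than $C$.
\end{proof}

We turn to (D2). Let $\widehat x\in\widehat Q$ be recurrent. Then the component $\widehat x$ contains a recurrent point $p$ of $f$. Indeed, choose a closed forward invariant set $Y\subset Q$ that is minimal among those meeting $\widehat x$, and take $p\in Y\cap\widehat x$. The set $\omega(p)\subset Y$ meets $\widehat x$, so it equals $Y$ and contains $p$.

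Let $K\subset\Lambda$ be the closure of the trajectory of $p$. Let $Z\subset\widehat Q$ be the image of $K\cap Q$, which is the orbit closure of $\widehat x$. The next lemma is the heart of the proof.

\begin{Lemma}\label{lemma_simple}
The geodesics $g_a$, $a\in P_K$, do not cross each other. They project to a minimal geodesic lamination $L\subset\Int R$ without closed leaves.
\end{Lemma}

\begin{proof}
Attaching an open collar to $P$ gives a plane, so we may regard $P$ as a subset of $\C$. Let $\mathcal X$ be the open set of pairs $(a,b)\in P_\Lambda\times P_\Lambda$ such that $g_a$ and $g_b$ cross transversally. For $(a,b)\in\mathcal X$ define
\[
\Phi\colon\R^2\times[0,1]\to\C,\qquad \Phi(s,s',u)=[r_u(b(s'))]-[r_u(a(s))].
\]
Its zeros satisfy the following.
\begin{itemize}
\item[(i)] There are none with $u=0$, since $\Phi=b-a$ there.
\item[(ii)] Those with $u=1$ satisfy $|s-s'|\le2\kappa$. Indeed, an orbit meets $\widetilde R$ at most once, so such a zero means $c_a(s)=c_b(s')$.
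\item[(iii)] For each $q>0$, those with $|s-s'|\le q$ form a bounded set, locally uniformly in $(a,b)$.
\end{itemize}
To prove (iii), note that at such a zero the points $r_u(a(s))$ and $r_u(b(s'))$ lie on one orbit, at most $q+2\kappa$ apart in time. By \eqref{estimates}, $d(c_a(s),c_b(s'))$ is bounded in terms of $q$ and $\kappa$. Since $g_a$ and $g_b$ cross, this keeps $c_a(s)$ and $c_b(s')$ at bounded distance from the crossing point, and so bounds $s$ and $s'$.

For large $T$, consider the two closed polygons $\sigma_+$ and $\sigma_-$ with successive vertices
\[
(-T,-T,0),\quad(-T,-T,1),\quad(\mp T,\pm T,1),\quad(T,T,1),\quad(T,T,0).
\]
By (i)--(iii), $\Phi$ does not vanish on them. Let $w_\pm(a,b)\in\Z$ be the winding number of $\Phi$ along $\sigma_\pm$. It does not depend on the large number $T$, and it is locally constant on $\mathcal X$. The cycle $\sigma_+-\sigma_-$ is, up to orientation, the boundary of the square $[-T,T]^2\times\{1\}$. The winding number of $\Phi$ along it is, up to sign, the algebraic intersection number of $c_a$ and $c_b$ in $\widetilde R$. This equals the intersection number of $g_a$ and $g_b$. Therefore
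\begin{equation}\label{difference}
w_+(a,b)-w_-(a,b)=\pm1 .
\end{equation}

We claim that, for pairs in $\mathcal X$ of the form $(a,\gamma a)$,
\begin{equation}\label{vanishing}
\theta(\gamma)>2\kappa\ \Rightarrow\ w_+(a,\gamma a)=0,\qquad
\theta(\gamma)<-2\kappa\ \Rightarrow\ w_-(a,\gamma a)=0 .
\end{equation}
Suppose that $q=\theta(\gamma)>2\kappa$. By \eqref{action},
\[
\Phi(s,s+q,u)=\gamma z-z,\qquad z=[r_u(a(s))].
\]
As $G$ acts freely on $P$, the map $\Phi$ has no zero with $s'=s+q$. Take $T$ so large that all zeros with $|s-s'|\le q$ have $|s|,|s'|<T$. Then the translates $\sigma_++(0,v,0)$, $0\le v\le q$, avoid the zeros. The last translate bounds a disc made of a rectangle in $\{s'=s+q\}$ and a triangle in $\{u=1,\ s'\geq s+q\}$. We have just seen that the rectangle contains no zero, and the triangle contains none by (ii). So $w_+=0$. The second implication is proved in the same way, with $\sigma_-$ and $q\le v\le0$.

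Now suppose that $(a,b)\in\mathcal X$ with $a,b\in P_K$. The lifts of the trajectory of $p$ are dense in $P_K$. Choose such a lift $a'$ close to $a$. Since $K$ is the $\omega$-limit set of $p$, there are $s_n\to+\infty$ and $\gamma_n\in G$ with $\gamma_n(a'(s_n))\to b(0)$. Then $\gamma_na'\to b$ and $\theta(\gamma_n)\to-\infty$. By \eqref{vanishing} and local constancy, $w_-(a,b)=0$. In the same way we find $b'$ close to $b$ and $a_n=\gamma'_nb'\to a$ with $\theta(\gamma'_n)\to-\infty$. As $b'=(\gamma'_n)^{-1}a_n$, we get $w_+(a,b)=0$. This contradicts \eqref{difference}.

By Lemma~\ref{lemma_track}, the set $\{g_a\mid a\in P_K\}$ is closed and $G$-invariant. So it projects to a geodesic lamination $L$ without closed leaves. The sequences $\gamma_n$ above show that the forward half of the leaf of $p$ accumulates on every leaf. In a geodesic lamination on a compact hyperbolic surface, the accumulation set of a half-leaf is a minimal sublamination \cite[Section~4.2]{CEG}. So $L$ is minimal.
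\end{proof}

The lamination $L$ may fail to distinguish some components of $Q$. To see all of them we shrink the block. Call $N'$ \emph{admissible} if it is the component containing $K$ of a block obtained by trimming $N$ to a surface in $\Int R$. Any two admissible blocks contain a third. Let $R'\subset R$ be the exit set of $N'$, and let $\widetilde R'\subset\widetilde R$ and $\widetilde N'\subset\widetilde N$ be the full preimages.

The lemmas above, applied to $N'$, give a hyperbolic metric on $R'$ and a minimal lamination $L'\subset\Int R'$. An orbit $a\in P_K$ lies in a component of $\widetilde N'$. Lift $a$ to the universal cover of this component, which is the universal cover of $N'$. Take its geodesic there, and project back. The result is an oriented leaf $g'_a$ of the preimage of $L'$ in $\widetilde R$, independent of the lift. It is homotopic to $a$ within $\widetilde N'$ by a homotopy with uniformly bounded tracks. Hence $g'_a$ is a properly embedded line in $\widetilde R$, boundedly homotopic to $g_a$, and it has a left side and a right side. Two such lines are equal or disjoint.

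\begin{Lemma}\label{lemma_separate}
Let $V\subset Q$ be open and closed. The following holds for all sufficiently small admissible blocks $N'$. If $a,b\in P_K$ satisfy $g'_a=g'_b$, and $a(k)$ lies over $V$ for some $k\in\Z$, then $b(k)$ lies over $V$.
\end{Lemma}

\begin{proof}
Choose small disjoint open neighborhoods $V_1$ of $V$ and $V_2$ of $Q\setminus V$ in $t^{-1}(0)$. Let $\Gamma$ be a wedge of two oriented circles of length one. On the neighborhood $U=\phi^{[-1/2,1/2]}(V_1\cup V_2)$ of $\Lambda$, define $\psi\colon U\to\Gamma$ by sending each segment through $V_i$ once around the $i$-th circle, at unit speed, starting from the wedge point. Then $t=\pi\circ\psi$ for a map $\pi\colon\Gamma\to\R/\Z$.

Choose $m$ so that $N_m=\{x\mid\phi^{[-m,m]}(x)\subset N\}$ lies in $U$. If $R'$ is close enough to $A$, all crossing segments of $N'$ have length at least $2m$. Sliding each point of $N'$ along its orbit to the nearest point of $N_m$ is then a continuous deformation that fixes $\Lambda\cap N'$. Composing with $\psi$ gives a map $\psi'\colon N'\to\Gamma$. It equals $\psi$ on $\Lambda\cap N'$, and $\pi\circ\psi'$ is homotopic to $t$ relative to this set.

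Lift $\psi'$ to a map from the universal cover of $N'$ to the tree covering $\Gamma$. If $g'_a=g'_b$, then $a$ and $b$ have lifts with the same geodesic, and these lifts are at finite Hausdorff distance. Their images in the tree follow the edges positively, so they are geodesic lines. These lines are at finite Hausdorff distance, so they coincide. A suitable lift of $\pi$ is injective on this line, and takes the value $k$ at the images of both $a(k)$ and $b(k)$. So the two images are equal, and the lemma follows.
\end{proof}

Let $E=\widetilde R\setminus\widetilde A$. For $a\in P_K$ we define the set $\cL(a)\subset E$ of points \emph{to the left of $a$}. Given $z\in E$, choose an admissible $N'$ with $z\notin\widetilde R'$, and put $z\in\cL(a)$ if $z$ is on the left of $g'_a$. The choice of $N'$ does not matter. Indeed, if $N''\subset N'$, then $g''_a$ and $g'_a$ are boundedly homotopic in $\widetilde N'$. After retracting $N'$ onto $R'$, they are boundedly homotopic in $\widetilde R'$, which avoids $z$. Note that $\cL(a)$ is open and closed in $E$.

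\begin{Lemma}\label{lemma_order}
The sets $\cL(a)$ have the following properties.
\begin{itemize}
\item[(a)] $\cL(\gamma a)=\gamma\cL(a)$, and $\cL(a)$ depends only on the component of $a$ in $P_\Lambda$.
\item[(b)] For each $z\in E$, the set $\{a\in P_K\mid z\in\cL(a)\}$ is open and closed in $P_K$.
\item[(c)] $\cL(a)\neq\varnothing$ and $\cL(a)\neq E$.
\item[(d)] If $\cL(a)\cap\cL(b)\neq\varnothing$ and $\cL(a)\cup\cL(b)\neq E$, then one of $\cL(a)$, $\cL(b)$ contains the other. The inclusion is strict if, for some $k\in\Z$, the points $a(k)$ and $b(k)$ lie over different components of $Q$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Equivariance is clear. By Lemma~\ref{lemma_comp} for $N'$, each component of $Q\cap N'$ lifts homeomorphically to the universal cover of $N'$, and the geodesic is constant on the lift.

(b) As $b\to a$, the lines $g'_b$ converge to $g'_a$ uniformly on compact parameter intervals. Their tails stay uniformly far from any given compact set, because $|\tau|$ is large on them. So a fixed path from $z$ to the other side of $g'_a$ has the same intersection number with $g'_b$ as with $g'_a$, for $b$ close to $a$. This number determines the side on which $z$ lies.

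(c) The limit set of $\widetilde R$ contains no arc, so each side of $g_a$ contains a boundary geodesic of $\widetilde R$. Thus each side contains points of $\partial\widetilde R\subset E$ arbitrarily far from $g_a$. Points that are far enough lie on the corresponding side of $g'_a$.

(d) Take $z_0\in\cL(a)\cap\cL(b)$ and $z_1\in E\setminus(\cL(a)\cup\cL(b))$. For all small $N'$, the lines $g'_a$ and $g'_b$ are equal or disjoint, and both have $z_0$ on the left and $z_1$ on the right. So their left sides are nested. As $\widetilde R'$ can be made to avoid any two further points of $E$, the sets $\cL(a)\setminus\cL(b)$ and $\cL(b)\setminus\cL(a)$ cannot both be non-empty.

Suppose that $a(k)$ and $b(k)$ lie over different components. An open and closed subset of $Q$ separates these components, so $g'_a\neq g'_b$ for small $N'$, by Lemma~\ref{lemma_separate}. Let $\Omega\subset\widetilde R$ be the closed region between the two lines. It is simply connected. If it were contained in $\Int\widetilde R'$, it would lift to a closed subset of the universal cover of $R'$ that misses the boundary and whose frontier consists of two distinct geodesics. This lift would be the whole region of the hyperbolic plane between these geodesics. The limit set of $R'$ would then contain an arc, which is false. So the interior of $\Omega$ meets $\partial\widetilde R'$. Since $\partial R'$ misses $A$, it also contains a point of $E\setminus\widetilde R'$. This point belongs to exactly one of $\cL(a)$, $\cL(b)$.
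\end{proof}

We can now show that $\widehat f|_Z$ is a Denjoy exchange, which finishes the proof of Theorem~\ref{thm_maps}.

First, $Z$ is minimal. Otherwise let $Z_1\subsetneq Z$ be closed, invariant and non-empty, and let $K_1\subset K$ be the suspension of the part of $K\cap Q$ over $Z_1$. Choose an open and closed set $V\subset Q$ that meets $K$ and misses $K_1$, and let $N'$ be given by Lemma~\ref{lemma_separate}. By Lemma~\ref{lemma_track}, the orbits of $K_1$ define a non-empty closed sublamination of $L'$. It is all of $L'$, by Lemma~\ref{lemma_simple}. So for every $a\in P_K$ there is $b\in P_{K_1}$ with $g'_b=g'_a$. Taking $a$ with some $a(k)$ over $V$, we contradict Lemma~\ref{lemma_separate}. By (D1), the minimal set $Z$ is infinite, so it is a Cantor set.

Next we embed $Z$ in $\R$. Given a point of $Z$, choose a component of $\widetilde Q$ over it and a point $a(k)$ in this component with $a\in P_K$. By Lemma~\ref{lemma_order}(c), there are $z_0\in\cL(a)$ and $z_1\in E\setminus\cL(a)$. By Lemma~\ref{lemma_comp} and Lemma~\ref{lemma_order}(a),(b), the component has a compact open neighborhood in $\widetilde Q\cap\tau^{-1}(k)$ that projects injectively to $Q$, and such that $z_0\in\cL(b)$ and $z_1\notin\cL(b)$ for all $b\in P_K$ passing through it. In this way $\cL$ becomes a function on an open and closed neighborhood of the given point of $Z$. By Lemma~\ref{lemma_order}(d), inclusion of the sets $\cL$ is a total order on this neighborhood. If $(\zeta_n)$ is a dense sequence in $E$, then
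\[
\sum_{n\,:\,\zeta_n\in\cL}2^{-n}
\]
is continuous and strictly increasing for this order. Partition $Z$ into finitely many open and closed pieces, each inside such a neighborhood, and place their images side by side. This embeds $Z$ in $\R$.

Near any point of $Z$, the order is given by inclusion of the sets $\cL$ along a local lift to $\widetilde Q$. By Lemma~\ref{lemma_order}(a), the choice of the local lift is irrelevant. The map $f$ lifts to $a(k)\mapsto a(k+1)$, which does not change the orbit $a$, nor the set $\cL(a)$. So $\widehat f|_Z$ is locally increasing. This proves (D2), and with it Theorem~\ref{thm_maps}.

\begin{proof}[Proof of Corollary~\ref{cor_maps}]
Inside the given neighborhood, choose an open and closed set $V\subset Q$ that contains all components in $Z$. The set $Q'=\bigcap_{n\in\Z}f^n(V)$ is a union of components of $Q$. It is isolated, being the maximal invariant set of a small neighborhood of $V$. Since $Z\subset\widehat{Q'}$, it is not of Denjoy type, so it contains a periodic orbit. For the last claim, note that non-empty compact invariant sets in shrinking neighborhoods of a minimal set converge to it in the Hausdorff topology.
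\end{proof}

\section{Proof of Theorem~\ref{thm_real}}

Let $T\colon Z\to Z$ be a Denjoy exchange, with $Z\subset\R$. Partition $Z$ into finitely many intervals mapped increasingly onto intervals. On each of them, extend $T$ affinely over the gaps and slightly beyond the ends. We get a finite union $I$ of disjoint compact intervals with $Z\subset\Int I$, and a locally increasing embedding $\sigma\colon I\to\R$ that extends $T$. Note that $\sigma^{-1}(Z)=Z$. Fix a countable dense set $D\subset\R\setminus Z$.

\begin{Lemma}\label{lemma_delta}
There is a continuous function $\delta\colon\R\to[0,+\infty)$, vanishing exactly on $Z$, whose sum diverges along every infinite forward or backward $\sigma$-orbit of a point of $D$.
\end{Lemma}

\begin{proof}
Let $(x_n)_{n\geq1}$ be such a half-orbit. It misses $Z$. Choose continuous functions $\chi_n\colon\R\to[0,1]$ equal to $0$ on $Z$ and to $1$ at $x_1,\dots,x_n$. Then $\sum_n\chi_n/(n(n+1))$ is continuous, takes values in $[0,1]$, vanishes on $Z$, and is at least $1/n$ at $x_n$. There are countably many half-orbits. Take a convergent sum of the corresponding functions with positive weights, and add the distance to $Z$.
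\end{proof}

On the union of rectangles $B=I\times[-1,1]$, define an orientation-preserving embedding
\[
F(x,y)=\bigl(\sigma(x),\ y+\tfrac12|y|+\delta(x)\bigr).
\]
It acts as $T$ on $Z\times\{0\}$. Along a full orbit $(x_n,y_n)$ in $B$, the bounded sequence $y_n$ has increments $\frac12|y_n|+\delta(x_n)\geq0$. So $y_n\to0$ as $n\to\pm\infty$, which forces $y_n=0$ and $x_n\in Z$ for all $n$. Thus $Z\times\{0\}$ is the maximal invariant set in $B$, and it is isolated.

We now construct an invariant measure on $S^2=\R^2\cup\{\infty\}$. For $n\geq1$, let $E_n$ be the set of $p\in B\setminus F(B)$ such that $p,\dots,F^{n-1}(p)\in B$ and $F^n(p)\notin B$. The sets $F^i(E_n)$, $0\le i\le n$, are pairwise disjoint. They cover $B\cup F(B)$, except for the compact set of points with an infinite half-orbit in $B$. By Lemma~\ref{lemma_delta} this compact set misses $D\times\R$, so it is nowhere dense.

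Let $\omega$ be the spherical area. Define a measure $m$ to be $\omega$ outside $B\cup F(B)$, zero on the exceptional compact set, and
\[
2^{-n}\sum_{j=0}^{n}F^{i-j}_*\bigl(\omega|_{F^j(E_n)}\bigr)\qquad\text{on }F^i(E_n).
\]
Then $m$ is finite, has no atoms, is positive on open sets, and satisfies $F_*(m|_B)=m|_{F(B)}$. Shrink the rectangles slightly so that $m(\partial B)=0$. By the Schoenflies theorem, $F|_B$ extends to an orientation-preserving homeomorphism of $S^2$, still denoted by $F$.

We conclude with the theorem of Oxtoby and Ulam \cite{OU}. On a compact connected manifold, consider two measures of the same finite mass that have no atoms, are positive on open sets, and vanish on the boundary. Then a homeomorphism fixing the boundary sends one to the other. Applying this to $F_*m$ and $m$ on $S^2\setminus\Int F(B)$, we modify $F$ outside $B$ so that it preserves $m$. Applying it on $S^2$, we conjugate $m$ to a multiple of $\omega$. The conjugated map has the required properties.

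\begin{thebibliography}{99}

\bibitem{BEM} Borman M.S., Eliashberg Y., Murphy E., Existence and classification of overtwisted contact structures in all dimensions, \emph{Acta Math.} \textbf{215} (2015), 281--361.

\bibitem{Brouwer} Brouwer L.E.J., Beweis des ebenen Translationssatzes, \emph{Math. Ann.} \textbf{72} (1912), 37--54.

\bibitem{CEG} Canary R.D., Epstein D.B.A., Green P., Notes on notes of Thurston, in \emph{Analytical and Geometric Aspects of Hyperbolic Space}, London Math. Soc. Lecture Note Ser., Vol.~111, Cambridge University Press, 1987, 3--92.

\bibitem{Churchill} Churchill R.C., Isolated invariant sets in compact metric spaces, \emph{J.~Differential Equations} \textbf{12} (1972), 330--352.

\bibitem{CDR} Colin V., Dehornoy P., Rechtman A., On the existence of supporting broken book decompositions for contact forms in dimension~3, \emph{Invent. Math.} \textbf{231} (2023), 1489--1539.

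\bibitem{CGH} Colin V., Ghiggini P., Honda K., Sutured Heegaard Floer and embedded contact homologies are isomorphic, arXiv:2403.16492.

\bibitem{CE} Conley C., Easton R., Isolated invariant sets and isolating blocks, \emph{Trans. Amer. Math. Soc.} \textbf{158} (1971), 35--61.

\bibitem{Eliashberg} Eliashberg Y., Classification of overtwisted contact structures on 3-manifolds, \emph{Invent. Math.} \textbf{98} (1989), 623--637.

\bibitem{EH} Eliashberg Y., Hofer H., A Hamiltonian characterization of the three-ball, \emph{Differential Integral Equations} \textbf{7} (1994), 1303--1324.

\bibitem{FV} Friedl S., Vidussi S., Twisted Alexander polynomials detect fibered 3-manifolds, \emph{Ann. of Math.} \textbf{173} (2011), 1587--1643.

\bibitem{GGL} Garc\'ia-Sassi A., Guih\'eneuf P.-A., Lessa P., Geodesic tracking and the shape of ergodic rotation sets, arXiv:2312.06249.

\bibitem{Handel} Handel M., One dimensional minimal sets and the Seifert conjecture, \emph{Ann. of Math.} \textbf{111} (1980), 35--66.

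\bibitem{Hempel} Hempel J., Residual finiteness for 3-manifolds, in \emph{Combinatorial Group Theory and Topology}, Ann. of Math. Stud., Vol.~111, Princeton University Press, 1987, 379--396.

\bibitem{HLC} Hryniewicz U.L., Le Calvez P., Local 3D Weinstein conjecture, \emph{SIGMA} (2026), Paper 120, arXiv:2611.39584.

\bibitem{Kuperberg} Kuperberg G., A volume-preserving counterexample to the Seifert conjecture, \emph{Comment. Math. Helv.} \textbf{71} (1996), 70--97.

\bibitem{LCT} Le Calvez P., Tal F.A., Forcing theory for transverse trajectories of surface homeomorphisms, \emph{Invent. Math.} \textbf{212} (2018), 619--729.

\bibitem{LCY} Le Calvez P., Yoccoz J.-C., Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe, \emph{Ann. of Math.} \textbf{146} (1997), 241--293.

\bibitem{LN} Long D.D., Niblo G.A., Subgroup separability and 3-manifold groups, \emph{Math.~Z.} \textbf{207} (1991), 209--215.

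\bibitem{MMM} McCord C., Mischaikow K., Mrozek M., Zeta functions, periodic trajectories, and the Conley index, \emph{J.~Differential Equations} \textbf{121} (1995), 258--292.

\bibitem{OU} Oxtoby J.C., Ulam S.M., Measure-preserving homeomorphisms and metrical transitivity, \emph{Ann. of Math.} \textbf{42} (1941), 874--920.

\bibitem{SG} S\'anchez-Gabites J.J., Using an invariant knot of a flow to find additional invariant structure, arXiv:2403.18805.

\bibitem{Schweitzer} Schweitzer P.A., Counterexamples to the Seifert conjecture and opening closed leaves of foliations, \emph{Ann. of Math.} \textbf{100} (1974), 386--400.

\bibitem{Stallings} Stallings J., Homology and central series of groups, \emph{J.~Algebra} \textbf{2} (1965), 170--181.

\bibitem{Taubes} Taubes C.H., The Seiberg--Witten equations and the Weinstein conjecture, \emph{Geom. Topol.} \textbf{11} (2007), 2117--2202.

\bibitem{Thomas} Thomas E.S., One-dimensional minimal sets, \emph{Topology} \textbf{12} (1973), 233--242.

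\end{thebibliography}

\end{document}
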